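```latex
\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\title{M\"obius rigidity for Anosov planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a simply connected surface with bounded geometry and Anosov geodesic flow is determined by the cross-ratio on its ideal boundary. No group action and no sign of the curvature are assumed. As a consequence, simple asymptotically hyperbolic surfaces are boundary rigid.
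\end{abstract}

\maketitle

\section{Introduction}

The ideal boundary $\partial M$ of a complete, simply connected and negatively curved manifold carries a {\it cross-ratio}, defined on quadruples of distinct points by
\[
[s_1,s_2,t_1,t_2]=\lim_{p_i\to s_i,\ q_i\to t_i}\big(d(p_1,q_1)+d(p_2,q_2)-d(p_1,q_2)-d(p_2,q_1)\big).
\]
A homeomorphism between two such boundaries is called {\it M\"obius} if it preserves cross-ratios. The {\it M\"obius rigidity problem} asks whether every M\"obius map is induced by an isometry. For maps that are equivariant under a cocompact group, this is the marked length spectrum problem \cite{Ota92}. Without a group there is no finite measure to average over, and the known proofs of length spectrum rigidity do not apply.

This article solves the problem for surfaces of bounded geometry, in a class that allows curvature of both signs. Let $(M,g)$ be a smooth, complete and simply connected surface without conjugate points, and assume that the Gauss curvature $K$ and each of its covariant derivatives are bounded. Let $r_-\le r_+$ be the stable and unstable (Green) solutions of the Riccati equation on the unit tangent bundle $SM$. We call $(M,g)$ an {\it Anosov plane} if
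\[
\inf_{SM}\,(r_+-r_-)>0,
\]
which expresses the uniform hyperbolicity of the geodesic flow. This holds if $K\le -1$, and for universal covers of closed Anosov surfaces. An Anosov plane is Gromov hyperbolic, and its cross-ratio is well defined (see Section \ref{sec:prelim}).

\begin{theorem}\label{thm:main}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be Anosov planes. Then every M\"obius homeomorphism $\psi\colon\partial M_1\to\partial M_2$ is induced by an isometry $F\colon (M_1,g_1)\to(M_2,g_2)$.
\end{theorem}

Our second result concerns asymptotically hyperbolic metrics $g=\rho^{-2}\bar g$ on the interior $M$ of a compact connected surface $\overline M$. Here $\rho$ is a boundary defining function, $\bar g$ is a smooth metric on $\overline M$, and $|d\rho|_{\bar g}=1$ on the boundary. Following \cite{GGSU}, $g$ is {\it simple} if it is non-trapping, has no conjugate points, and has no non-zero Jacobi field that decays at both ends of a geodesic. The {\it renormalised boundary distance} of distinct points $s,t\in\partial\overline M$ is then
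\[
d^R_g(s,t)=\lim_{p\to s,\ q\to t}\big(d(p,q)+\log\rho(p)+\log\rho(q)\big).
\]

\begin{theorem}\label{thm:ah}
Let $g_1$ and $g_2$ be simple asymptotically hyperbolic metrics on the surface $M$ with $d^R_{g_1}=d^R_{g_2}$. Then $g_1=F^*g_2$ for a diffeomorphism $F$ of $\overline M$ that fixes the boundary pointwise.
\end{theorem}

\begin{remark}
The bounds on the derivatives of $K$ are used throughout. Theorem \ref{thm:main} therefore does not cover every $\mathrm{CAT}(-1)$ surface, and we make no claim in higher dimensions.
\end{remark}

The guiding idea comes from the work of Bohr, Monard and Paternain \cite{BMP} on biholomorphisms of the transport twistor space $Z=\{(x,v)\in TM:|v|\le1\}$. Holomorphic functions on $Z$ correspond to first integrals of the geodesic flow that are fibrewise holomorphic. They show that an orbit equivalence which preserves such functions is severely constrained on each boundary circle $S_xM$ of a simple surface, by one-variable function theory. We obtain a constraint of this kind on {\it every} circle $S_xM$. The argument has three parts:
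\begin{itemize}[itemsep=3pt]
\item The cross-ratio determines a Hilbert transform at infinity, and through it the square integrable holomorphic first integrals (Proposition \ref{prop:transfer}).
\item For each $y\in M$ there is a bounded holomorphic function on $Z$ that vanishes on the fibre over $y$ and has a controlled argument (Proposition \ref{prop:blaschke}). We call it a {\it Blaschke factor}.
\item A count of sign changes for these functions shows that $\psi$ takes concurrent geodesics to concurrent geodesics (Proposition \ref{prop:pencil}).
\end{itemize}
In the Poincar\'e disk, with coordinates $(z,\mu)$ on $Z$, the Blaschke factor of the origin is
\[
\frac12\Big(\frac{z+\mu}{1+\bar z\mu}+\frac{z-\mu}{1-\bar z\mu}\Big)=\frac{z-\bar z\mu^2}{1-\bar z^2\mu^2}.
\]
On $SM$ it assigns to a geodesic the Euclidean midpoint of its two endpoints.

\subsection{Relationship to earlier work}
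The equivariant, cocompact case of Theorem \ref{thm:main} is due to Otal \cite{Ota90} and Croke \cite{Cro90} in negative curvature, and to Guillarmou, Lefeuvre and Paternain \cite{GLP} for Anosov surfaces. Otal and Croke average an angle over the unit tangent bundle. The proof in \cite{GLP} first recovers the conformal class, in the spirit of Pestov and Uhlmann \cite{PU}, and then finds the conformal factor by Katok's comparison of areas. Such averages have no evident substitute on a non-amenable plane. The third part of our argument replaces them.

Without a group, Bourdon \cite{Bou96} proved M\"obius rigidity when one of the spaces is a rank one symmetric space. Biswas showed that M\"obius maps between boundaries of proper, geodesically complete $\mathrm{CAT}(-1)$ spaces extend to $(1,\log 2)$-quasi-isometries \cite{Bis15}, and proved local and infinitesimal rigidity results \cite{Bis16}. An isometric extension for surfaces of pinched negative curvature was announced in the preprint \cite{Bis18}. We have not been able to confirm its status, and the later paper \cite{IM} obtains only quasi-isometries for general surfaces of that kind. Our proof is independent of these works, none of which allows positive curvature.

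Boundary rigidity for asymptotically hyperbolic manifolds was formulated by Graham, Guillarmou, Stefanov and Uhlmann \cite{GGSU}. It was proved for negatively curved surfaces by Lefeuvre \cite{Lef20}, and studied within a conformal class by Humbert and Mu\~noz-Thon \cite{HM26}. Theorem \ref{thm:ah} needs neither restriction.

Several tools are borrowed. The commutator formula for the Hilbert transform and the construction of first integrals with a prescribed fibre mean are from \cite{PU}. Exponentiating such first integrals is the method of holomorphic integrating factors \cite{SU}. Our count of sign changes is a function theoretic relative of the uniqueness arguments for holomorphic disks in \cite{LM,Roc}. The final passage from concurrent geodesics to an isometry is Otal's \cite{Ota90}.

\subsection*{Organisation of the article}
Section \ref{sec:prelim} collects the geometry of Anosov planes, and Section \ref{sec:normal} treats their X-ray transform. Section \ref{sec:holo} contains the two results on holomorphic first integrals. Theorems \ref{thm:main} and \ref{thm:ah} are proved in Sections \ref{sec:main} and \ref{sec:ah}.

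\section{Preliminaries}\label{sec:prelim}

Let $(M,g)$ be an oriented Anosov plane with a base point $o$. We write $\varphi_t$ for the geodesic flow and $\gamma_v$ for the geodesic determined by $v\in SM$. The geodesic vector field $X$, the vertical vector field $V$ and $H=[V,X]$ satisfy $[V,H]=-X$ and $[X,H]=KV$. All three preserve the measure $dA\,d\theta$, which is used for integrals over $SM$. The letter $C$ denotes constants that may change from line to line.

\subsection{Jacobi fields}
The functions $r_\pm$ are bounded and solve $Xr+r^2+K=0$. Put
\[
D=r_+-r_-\ge 2\lambda>0,\qquad U_\pm=H+r_\pm V,\qquad J_\pm(t)=\exp\int_0^t r_\pm(\varphi_\sigma v)\,d\sigma .
\]
Then $(X+r_\pm)U_\pm=U_\pm X$ and $XD=-(r_++r_-)D$. Hence $J_+J_-=D(v)/D(\varphi_tv)$ is bounded above and below. Since $J_+/J_-=\exp\int_0^t D$, it follows that
\begin{equation}\label{eq:hyp}
J_+(\sigma)/J_+(t)+J_-(t)/J_-(\sigma)\le Ce^{-\lambda(t-\sigma)},\qquad \sigma\le t.
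\end{equation}
Let $j(x,p)=j(p,x)$ be the area density at $p$ in polar coordinates centred at $x$. If $v\in S_xM$ points to $p$ and $d=d(x,p)$, then $j=(J_+(d)-J_-(d))/D(v)$. Thus
\begin{equation}\label{eq:logj}
\log j(x,p)=\int_0^d r_+(\varphi_tv)\,dt-\log D(v)+O(e^{-\lambda d}),\qquad d\ge1,
\end{equation}
and every normal Jacobi field on an interval $[0,T]$ with $T\ge1$ satisfies
\begin{equation}\label{eq:dirichlet}
|Y(t)|+|Y'(t)|\le Ce^{-\lambda t}|Y(0)|+Ce^{-\lambda(T-t)}|Y(T)|.
\end{equation}

For $1\le\sigma\le t$, the radial projection from the exterior of $B(x,t)$ to $\partial B(x,\sigma)$ is $Ce^{-\lambda(t-\sigma)}$-Lipschitz. So rays diverge exponentially, and $M$ is Gromov hyperbolic \cite[Section III.H.1]{BH}. Thinness of triangles and the same projection bound angles in terms of Gromov products:
\begin{equation}\label{eq:angle}
\angle_x(p,q)\le Ce^{-\lambda (p|q)_x}.
\end{equation}
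We identify $\partial M$ with the oriented circle $S_oM$ and write $ds$ for its angular measure. Two distinct points of $\partial M$ are joined by a geodesic, which is unique by \eqref{eq:dirichlet}. The smooth surface $\G=SM/\varphi$ of oriented geodesics is therefore homeomorphic to $\{(s,t)\in\partial M\times\partial M:s\ne t\}$, where $s$ is the backward and $t$ the forward endpoint. We identify functions on $\G$ with first integrals on $SM$.

\begin{lemma}\label{lem:bounds}
\begin{enumerate}[label=\rm(\roman*)]
\item The functions $r_\pm$ are Lipschitz on $SM$.
\item On $\{d(x,p)\ge1\}$, the derivatives in $p$ of any positive order of $d(x,p)$, of $\log j(x,p)$, and of the direction at $x$ of the segment $[x,p]$ are uniformly bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $r_+=\lim_{T\to\infty}r_T$, where $r_T(v)=J'(0)/J(0)$ and $J$ is a Jacobi field along $\gamma_v$ with $J(-T)=0$. Vary $v$ at unit speed, with variation field $Y$. Differentiating the Riccati equation gives
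\[
\dot r_T=-\int_{-T}^0\big(J(t)/J(0)\big)^2\,dK(Y(t))\,dt.
\]
For $t\le0$ and $T\ge1$ we have $|J(t)/J(0)|\le CJ_+(t)$ and $|Y(t)|\le CJ_-(t)\le C/J_+(t)$. So $\dot r_T$ is bounded, by \eqref{eq:hyp}. Reversing time treats $r_-$.

(ii) Use polar coordinates $(r,\theta)$ about $x$, and put $E=j^{-1}\partial_\theta$ and $\kappa=\partial_r\log j$. Then $\kappa$ is bounded for $r\ge1$, $\partial_r\kappa=-\kappa^2-K$ and $[\partial_r,E]=-\kappa E$. Apply $E^k$, with $k\ge1$, to the equations for $\kappa$ and $\log j$. By induction on $k$,
\[
(\partial_r+(k+2)\kappa)E^k\kappa=O(1),\qquad(\partial_r+k\kappa)E^k\log j=O(1).
\]
Indeed, the right hand sides involve only derivatives of $K$ and quantities already estimated. The data at $r=1$ are bounded, and $\exp(-\int_\sigma^r\kappa)\le Ce^{-\lambda(r-\sigma)}$. This bounds $E^k\kappa$ and $E^k\log j$, and the equations then bound the radial derivatives. Finally, $\kappa$ is the only connection coefficient of the frame $(\partial_r,E)$, and $E\theta=1/j$.
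\end{proof}

\subsection{The Liouville measure}
Let $L$ be the measure on $\G$ with $dA\,d\theta=dL\,dt$. Let $\nu_x$ be the image of the angular measure on $S_xM$ under $v\mapsto\gamma_v(-\infty)$.

\begin{lemma}\label{lem:liouville}
The cross-ratio is well defined, and for $s_1,s_2,t_1,t_2$ in cyclic order it equals $L([s_1,s_2]\times[t_1,t_2])$. Moreover, $d\nu_x=P_x(s)\,ds$ and $dL=\ell(s,t)\,ds\,dt$ with positive continuous densities, and
\begin{equation}\label{eq:visual}
j(o,x)P_x(s)\to\ell(s,t)\quad\text{as }x\to t,
\end{equation}
locally uniformly in $s\ne t$.
\end{lemma}

\begin{proof}
For a bounded Lipschitz function $R$ on $SM$, let $S(p,x)$ be its integral along the segment from $p$ to $x$. By \eqref{eq:dirichlet}, $S$ is Lipschitz in each variable on $\{d\ge1\}$. Suppose that $(p|x)_o$ stays bounded, and let $q\in[o,p]$ be at distance $T$ from $o$. Again by \eqref{eq:dirichlet}, the segment $[p,x]$ passes within $O(e^{-\lambda T})$ of $q$. So $S(p,o)-S(p,x)$ changes by $O(e^{-\lambda T})$ when $p$ is replaced by $q$. The same applies at the end $x$. Therefore $S(p,o)+S(o,x)-S(p,x)$ extends continuously to pairs of distinct points of $M\cup\partial M$.

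The choice $R=1$ gives the existence of the cross-ratio. The choice $R=r_+$, with \eqref{eq:logj} and the fact that $\angle_p(o,x)\to0$, shows that the limits
\[
P_x(s)=\lim_{p\to s}\frac{j(o,p)}{j(x,p)},\qquad \ell(s,t)=\lim_{p\to s,\ x\to t}\frac{j(o,p)\,j(o,x)}{j(x,p)}
\]
exist locally uniformly and are positive. This implies \eqref{eq:visual}.

On the geodesics joining two curves with arc length parameters $\sigma,\sigma'$ one has
\[
dL=|\partial_\sigma\partial_{\sigma'}d|\,d\sigma\,d\sigma'=j^{-1}\cos\beta\cos\beta'\,d\sigma\,d\sigma',
\]
where $\beta,\beta'$ are the angles with the normals. Similarly, the angular measure at $x$ induces $j^{-1}\cos\beta\,d\sigma$ on a curve. Apply this to arcs of a circle about $o$, on which $d\sigma=j(o,\cdot)\,ds$, and let the radius tend to infinity. The angles tend to zero by \eqref{eq:angle}, and the remaining claims follow.
\end{proof}

\subsection{Holomorphic first integrals}
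Write $u=\sum_k u_k$ for the vertical Fourier series of a function on $SM$, so that $u_0$ is the fibre mean. We call $u$ {\it even} if $u(-v)=u(v)$, and {\it fibrewise holomorphic} if $u_k=0$ for $k<0$. Fibrewise holomorphic first integrals are the boundary values of holomorphic functions on $Z$, see \cite{BP}. We shall work only with these boundary values.

The fibrewise Hilbert transform is $\Hi u=-i\sum_k\operatorname{sgn}(k)u_k$. The operators $\eta_\pm=(X\mp iH)/2$ shift Fourier modes by $\pm1$. If $u\in L^2_{\rm loc}(SM)$ is even and $Xu=0$, then $X\sum_{\pm k>0}u_k=-\eta_\pm u_0$. This gives the formula of Pestov and Uhlmann,
\begin{equation}\label{eq:PU}
X\Hi u=Hu_0.
\end{equation}

\section{The X-ray transform of an Anosov plane}\label{sec:normal}

For $f\in C_c^\infty(SM)$ put $If=\int_\R f\circ\varphi_t\,dt\in C_c^\infty(\G)$. For $k\in C_c^\infty(M)$ define
\[
Nk=(Ik)_0,\qquad N_\perp k=-(HIHk)_0 .
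\]
These operators are symmetric, and
\begin{equation}\label{eq:normal}
\|Ik\|^2_{L^2(\G)}=2\pi\langle Nk,k\rangle,\qquad\|IHk\|^2_{L^2(\G)}=2\pi\langle N_\perp k,k\rangle .
\end{equation}
Let $\omega$ be a smooth function with $|\omega-d(o,\cdot)|\le1$ whose derivatives of positive order are bounded, and set $H^s_\eps=e^{-\eps\omega}H^s(M)$. We use the uniform pseudodifferential calculus on manifolds of bounded geometry \cite{Kor,Shu}. Its operators have kernels supported at bounded distance from the diagonal and act boundedly between Sobolev spaces. Uniformly elliptic operators have parametrices in this calculus.

\begin{lemma}\label{lem:structure}
There is $\eps_0>0$ with the following property. Each of $N$ and $N_\perp$ is the sum of a uniformly elliptic operator, with principal symbol $2|\xi|^{-1}$ and $2|\xi|$ respectively, and an operator that is bounded $H^s_\eps\to H^{s'}_\eps$ for all $s,s'$ and all $|\eps|<\eps_0$.
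\end{lemma}

\begin{proof}
The kernel of $N$ is $1/(\pi j(x,p))$. The operator $N_\perp$ is obtained by composing, on both sides, first order operators with the normal operator on $1$-forms. The latter has kernel proportional to $e\otimes e'/j$, where $e$ and $e'$ are the unit tangents at the ends of $[x,p]$.

Split the kernels with a cutoff in $d(x,p)$ which equals $1$ on $[0,1]$. The parts near the diagonal are the usual pseudodifferential normal operators \cite{PU,PSU}, and their symbols are uniformly bounded because the geometry is. The principal symbols are $\int\delta(\xi(v))\,d\theta=2|\xi|^{-1}$ and $\int\xi(v^\perp)^2\delta(\xi(v))\,d\theta=2|\xi|$.

By Lemma \ref{lem:bounds}, the remaining kernels and all their derivatives in $x$ alone, or in $p$ alone, are $O(1/j)$. We claim that $e^{\eps d}/j$ is the kernel of a bounded operator on $L^2$ if $\eps<b:=\lambda/4$. Let $\theta$ be the angle at $x$ between $v$ and the direction of $o$. By \eqref{eq:angle},
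\[
e^{-b\,d(o,\gamma_v(t))}=e^{-b\,d(o,x)}e^{-bt}e^{2b(o|\gamma_v(t))_x}\le Ce^{-b\,d(o,x)}e^{-bt}|\theta|^{-1/2}.
\]
Since $j^{-1}dA=dt\,d\theta$, the claim follows from Schur's test with the function $e^{-b\,d(o,\cdot)}$. After conjugation by $e^{\eps\omega}$, the remaining parts thus map $L^2\to H^m$ and, by duality, $H^{-m}\to L^2$ for every $m$. Interpolation finishes the proof.
\end{proof}

In particular $I\colon L^2(M)\to L^2(\G)$ is bounded, and so is the map $u\mapsto u_0$ in the opposite direction. For $k\in C_c^\infty(M)$, integration along rays gives $|k|\le\frac12N|dk|$. Hence we have the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\|k\|_{L^2}\le C\|dk\|_{L^2},
\end{equation}
and the Laplacian $\Delta\colon H^{s+2}\to H^s$ is an isomorphism for all $s$.

The next estimate is a form of the Pestov identity. It takes the place of the compactness argument that is normally used to invert $N$.

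\begin{lemma}\label{lem:pestov}
Let $k\in C_c^\infty(M,\R)$, and let $f=k$ or $f=Hk$. Then
\[
\|f\|_{L^2}^2\le C\|If\|_{L^2(\G)}\|f\|_{H^2},
\]
where the last norm is that of a function or $1$-form on $M$.
\end{lemma}

\begin{proof}
For smooth real functions $\alpha,\beta$ on $SM$, one of them compactly supported, put $Q(\alpha,\beta)=\int D^{-1}\,U_-\alpha\,U_+\beta$. Then
\begin{equation}\label{eq:antisym}
Q(\alpha,\beta)-Q(\beta,\alpha)=\int(H\alpha\,V\beta-V\alpha\,H\beta)=\int\beta\,X\alpha .
\end{equation}
Write $If=f_++f_-$ with $f_\pm=\int_0^\infty f\circ\varphi_{\pm t}\,dt$, so that $Xf_\pm=\mp f$. Set
\[
p=U_-f_++Vf,\qquad q=U_+f_--Vf,\qquad Y=(p+q)/D,\qquad c=Hf-XVf.
\]
We have $U_-f_+=\int_0^\infty J_-(t)\,(U_-f)\circ\varphi_t\,dt$, and a similar formula for $U_+f_-$. By \eqref{eq:hyp}, $p$ and $q$ lie in $L^2(SM)$. Direct computation gives
\[
(X+r_-)p=-c,\qquad(X+r_+)q=c,\qquad XY=(r_+p+r_-q)/D,\qquad(X-r_-)Y=p .
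\]
Apply \eqref{eq:antisym} to $(f_-,f)$ and use that $X$ is skew-adjoint on $L^2(SM)$:
\begin{align*}
Q(If,f)&=\|f\|^2+\int D^{-1}\big((p-Vf)\,U_+f+(q+Vf)\,U_-f\big)\\
&=\|f\|^2-\|Vf\|^2+\int(Y\,Hf+XY\,Vf)\\
&=\|f\|^2-\|Vf\|^2+\int Yc\ =\ \|f\|^2-\|Vf\|^2+\|p\|^2 .
\end{align*}
If $f=k$, this is at least $\|f\|^2$. If $f=Hk$, then $\|Vf\|=\|f\|$ and $c=\Delta k$. In that case
\[
2\|f\|^2=-\int_{SM}k\,\Delta k=\int_{SM}(r_-k-Xk)\,p\le C\|f\|\,\|p\|
\]
by \eqref{eq:poincare}. So $\|f\|^2\le C\,Q(If,f)$ in both cases.

Since $r_\pm$ are Lipschitz, we may integrate $U_-$ by parts in $Q(If,f)$. Let $h=|f|+|\nabla f|+|\nabla^2f|$, a function on $M$. Then
\[
Q(If,f)\le C\int_{SM}|If|\,h=C\int_\G|If|\,Ih\,dL\le C\|If\|_{L^2(\G)}\|h\|_{L^2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:iso}
\begin{enumerate}[label=\rm(\roman*)]
\item The operator $N_\perp$ is injective on $L^2(M)$.
\item For every $s$ and all sufficiently small $\eps$, the maps $N\colon H^s_\eps\to H^{s+1}_\eps$ and $\Delta\colon H^{s+2}_\eps\to H^s_\eps$ are isomorphisms.
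\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:structure}, both $N$ and $N_\perp$ have parametrices modulo operators that map every $H^s$ to every $H^{s'}$. Their kernels on any $H^s$ therefore lie in $\bigcap_mH^m$. These kernels are trivial by \eqref{eq:normal}, \eqref{eq:poincare} and Lemma \ref{lem:pestov}, extended by density. This proves (i).

The same lemma gives $\|k\|^{3/2}\le C\|Nk\|^{1/2}\|k\|_{H^2}$, and hence $\|k\|\le\delta\|k\|_{H^2}+C_\delta\|Nk\|$ for every $\delta>0$. Combined with the elliptic estimate $\|k\|_{H^2}\le C\|Nk\|_{H^3}+C\|k\|$, this shows that $N\colon H^2\to H^3$ has closed range. Its cokernel is the kernel of $N$ on $H^{-3}$, so it is an isomorphism. The parametrix extends this to every $s$. Finally, $e^{\eps\omega}Ne^{-\eps\omega}$ and $e^{\eps\omega}\Delta e^{-\eps\omega}$ are bounded holomorphic families for small complex $\eps$. They are continuous in norm, so they stay invertible near $\eps=0$.
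\end{proof}

\section{Holomorphic functions on twistor space}\label{sec:holo}

\subsection{The Hilbert transform at infinity}
Fix $t\in\partial M$. The primitive $\tau(s)=\int^s\ell(\sigma,t)\,d\sigma$ identifies $\partial M\setminus\{t\}$ with an interval. Define
\[
\Hi_\infty u(s_0,t)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{u(s,t)}{\tau(s_0)-\tau(s)}\,d\tau(s).
\]
Since $dL=d\tau\,dt$, this is a bounded operator on $L^2(\G)$. It does not change if $\tau$ is composed with an increasing affine map.

\begin{lemma}\label{lem:limit}
If $u\in C_c^\infty(\G)$, then $(\Hi u)(\varphi_Tv)\to\Hi_\infty u(v)$ as $T\to+\infty$, boundedly for $v$ in compact subsets of $SM$.
\end{lemma}

\begin{proof}
Let $x=\gamma_v(T)$ and $t=\gamma_v(+\infty)$, and let $\theta$ be the angle on $S_xM$ measured from $\varphi_Tv$. Choose a ball $B$ about $o$ that contains the footpoint of $v$ and meets every geodesic in the support of $u$. By Lemma \ref{lem:bounds}, $j(x,\cdot)$ is comparable to $j(o,x)$ on $B$. So $u|_{S_xM}$ is supported in two arcs of length $O(1/j(o,x))$, about $\theta=0$ and $\theta=\pi$. The second arc contributes $o(1)$ to
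\[
(\Hi u)(\varphi_Tv)=-\frac1{2\pi}\,\mathrm{p.v.}\!\int u\cot(\theta/2)\,d\theta .
\]
On the first arc use the bounded variable $\vartheta=j(o,x)\theta$. The Jacobi fields that vanish at $x$ with unit derivative are $O(j(o,x))$ over $B$, and so are their derivatives. Hence $u$ is Lipschitz in $\vartheta$, uniformly in $T$. The forward endpoints of the geodesics in question tend to $t$. Their backward endpoints $s$ stay in a compact part of $\partial M\setminus\{t\}$, where $d\vartheta=j(o,x)P_x(s)\,ds$ tends to $d\tau$ by \eqref{eq:visual}. The claim follows by dominated convergence.
\end{proof}

For $f\in C_c^\infty(SM)$ let $R_Tf=\int_0^Tf\circ\varphi_{-t}\,dt$. Integrating by parts in the fibre gives
\[
(HR_Tf)_0=\big(U_+R_Tf+(Vr_+)R_Tf\big)_0 ,\qquad U_+R_Tf=\int_0^TJ_+(-t)\,(U_+f)\circ\varphi_{-t}\,dt .
\]
So $|(HR_Tf)_0|\le CNh$, where $h\in C_c(M)$ dominates $|f|+|df|$. It follows that $(HR_Tf)_0$ converges in $L^2(M)$ as $T\to\infty$. We denote the limit by $\Xi f$.

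\begin{lemma}\label{lem:identity}
For every even $u\in L^2(\G)$ and every $f\in C_c^\infty(SM)$,
\[
\int_{SM}(\Hi_\infty u-\Hi u)\,f=\lim_{T\to\infty}\int_{SM}(Hu_0)\,R_Tf=-2\pi\int_Mu_0\,\Xi f .
\]
Here $Hu_0$ is understood as a distribution.
\end{lemma}

\begin{proof}
The second equality holds because $u_0\in L^2(M)$. By \eqref{eq:PU}, the middle integral equals $\int(\Hi u\circ\varphi_T-\Hi u)f$. For $u\in C_c^\infty(\G)$ the claim now follows from Lemma \ref{lem:limit}. The two outer expressions are continuous in $u\in L^2(\G)$, so it holds in general.
\end{proof}

\begin{proposition}\label{prop:transfer}
An even function $u\in L^2(\G)$ is fibrewise holomorphic if and only if $\Hi_\infty u=-iu$.
\end{proposition}

\begin{proof}
If $u$ is fibrewise holomorphic, then $\eta_-u_0=0$. So $u_0$ is a harmonic function in $L^2(M)$ and must vanish. Lemma \ref{lem:identity} gives $\Hi_\infty u=\Hi u=-iu$.

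Conversely, let $\Hi_\infty u=-iu$. Apply Lemma \ref{lem:identity} to the odd function $f=Hk$, with $k\in C_c^\infty(M)$. The left hand side vanishes, since $\Hi_\infty u$ and $\Hi u$ are even. The antipodal map reverses both $X$ and $H$, which shows that $\Xi Hk=-\frac12N_\perp k$. Hence $N_\perp u_0=0$, and $u_0=0$ by Proposition \ref{prop:iso}. The lemma now gives $\Hi u=\Hi_\infty u=-iu$, so $u$ has no negative modes.
\end{proof}

\subsection{Blaschke factors}
Fix $y\in M$. Let $w$ be a local holomorphic coordinate with $w(y)=0$, and let $\chi$ be a cutoff that equals $1$ near $y$ and has small support. By Proposition \ref{prop:iso} we can correct $\chi\log|w|$ by a smooth element of $H^4_\eps$, for some $\eps>0$, to obtain a function $G$ with $\Delta G=2\pi\delta_y$. Both $G$ and $dG$ decay exponentially.

Since $M$ is simply connected, $G=\log|z_y|$ for a holomorphic function $z_y$. This function has a single simple zero, and $|z_y|\to1$ at infinity. It is therefore a biholomorphism onto the open unit disk $\DD$. As $dz_y$ decays exponentially, the limit
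\[
\zeta_y(\gamma)=\lim_{T\to+\infty}z_y(\gamma(T))
\]
exists for every $\gamma\in\G$.

\begin{proposition}\label{prop:blaschke}
There is a bounded, continuous, even and fibrewise holomorphic function $u_y$ on $\G$ with the following properties:
\begin{enumerate}[label=\rm(\roman*)]
\item $u_y=m_yn_y$, where $m_y\colon\G\to\R$ and $n_y\colon\G\to\mathbb S^1$ are continuous;
\item $m_y$ vanishes exactly on the geodesics through $y$, and otherwise its sign records the side of the geodesic on which $y$ lies;
\item $n_y$ has degree one on the fibres of $SM$;
\item $u_y-\zeta_y\in L^2(\G)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent{\it Step 1 (A first integral with mean $G$).}
Put $k_0=-\chi/(2d(y,\cdot))$. This is a conormal distribution at $y$ with principal symbol $-\pi|\xi|^{-1}$. By Lemma \ref{lem:structure}, $Nk_0$ has principal symbol $-2\pi|\xi|^{-2}$, and so does $G$. Their difference has a symbol of order $-3$, so $G-Nk_0\in H^{7/4}_\eps$. After decreasing $\eps$, Proposition \ref{prop:iso} provides a real function $k_1\in H^{3/4}_\eps$ with $Nk_1=G-Nk_0$. The first integral
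\[
\Lambda=Ik_0+Ik_1
\]
is real and even, and $\Lambda_0=G$.

\smallskip
\noindent{\it Step 2 (Its singularity).}
Cut the integral $Ik_1(v)$ into pieces of unit length, indexed by $n\in\mathbb Z$. By the trace theorem, the $n$th piece is $O(e^{-\eps d(o,\gamma_v(n))})$. The trace of an $H^{3/4}$ function on a curve has a H\"older dependence on the curve, as one sees by interpolating between $H^{5/8}$ and $H^{13/8}$. So the $n$th piece is H\"older in $v$, with a fixed exponent and with constant $O(e^{C|n|})$. Summing, we find that $Ik_1$ is bounded and locally H\"older.

The function $Ik_0$ is non-positive, has compact support in $\G$, and is smooth away from the geodesics through $y$. Near these geodesics, the signed distance $p$ from $y$ to $\gamma$ is a smooth function on $\G$. By the Morse lemma with parameters, $d(y,\gamma(t))^2=p^2+\sigma^2$ in a smooth coordinate $\sigma$ along $\gamma$. Thus
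\[
Ik_0=-\frac12\int\frac{b(\gamma,\sigma)}{\sqrt{p^2+\sigma^2}}\,d\sigma ,
\]
where $b$ is smooth, compactly supported in $\sigma$, and equal to $1$ at $p=\sigma=0$. It follows that $Ik_0-\log|p|$ is locally H\"older there.

In particular, $\Lambda$ is bounded above and lies in $L^2(\G)$. Over $M\setminus\{y\}$, let $\alpha$ be the angle from the direction of $y$ to $v$. The functions $p$ and $\sin\alpha$ vanish to first order on the same hypersurface. Hence
\begin{equation}\label{eq:Lambda}
\Lambda=\log|\sin\alpha|+\beta,\qquad\beta\text{ locally H\"older}.
\end{equation}

\smallskip
\noindent{\it Step 3 (Exponentiation).}
Over $M\setminus\{y\}$ define
\[
u_y=\frac{z_y}{|z_y|}\exp(\Lambda+i\Hi\Lambda).
\]
The Cauchy--Riemann equations give $X\arg z_y=-HG$, while $X\Hi\Lambda=HG$ by \eqref{eq:PU}. So $u_y$ is a first integral. It is even, and it is bounded because $|u_y|=e^\Lambda$. From \eqref{eq:Lambda} and $\Hi\log|\sin\alpha|=\arg(1-e^{2i\alpha})$ we obtain
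\[
u_y=\frac{z_y}{2|z_y|}\,(1-e^{2i\alpha})\,e^{\beta+i\Hi\beta}=m_yn_y,\qquad m_y=e^\beta\sin\alpha,\qquad n_y=\frac{z_y}{i|z_y|}\,e^{i\alpha+i\Hi\beta}.
\]
Thus $u_y$ is fibrewise holomorphic. The functions $m_y$ and $n_y$ are continuous, since $\beta$ is H\"older. They are constant along each geodesic that misses $y$, because there $m_y=\pm e^\Lambda$ with a fixed sign. By continuity they descend to $\G$. Properties (i)--(iii) can now be read off.

\smallskip
\noindent{\it Step 4 (Behaviour at infinity).}
The integral $A=\int_0^\infty(HG)\circ\varphi_t\,dt$ converges absolutely almost everywhere and is locally integrable on $SM$. Lemma \ref{lem:identity} gives $\Hi_\infty\Lambda=\Hi\Lambda+A$, and $\zeta_y=e^{-iA}z_y/|z_y|$. Hence, almost everywhere,
\[
u_y=\zeta_y\exp(\Lambda+i\Hi_\infty\Lambda).
\]
The exponent lies in $L^2(\G)$ and its real part is bounded above. This proves (iv).
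\end{proof}

The Blaschke factors are not square integrable themselves, but they generate functions that are.

\begin{lemma}\label{lem:decay}
For every $\gamma\in\G$ there is a bounded, continuous, even and fibrewise holomorphic function $h\in L^2(\G)$ with $h(\gamma)\ne0$.
\end{lemma}

\begin{proof}
Take distinct points $y,y'$ on $\gamma$. Then $(1-\bar bz_y)z_{y'}=c(z_y-b)$, where $b=z_y(y')\ne0$ and $|c|=1$. The limits $\zeta_y$ and $\zeta_{y'}$ satisfy the same relation. Put
\[
h=(1-\bar bu_y)u_{y'}-c(u_y-b).
\]
Then $h\in L^2(\G)$ by Proposition \ref{prop:blaschke}(iv), and $h(\gamma)=cb\ne0$.
\end{proof}

\section{M\"obius rigidity}\label{sec:main}

We now prove Theorem \ref{thm:main}. Orient $M_1$ and $M_2$ so that $\psi$ preserves orientation, and let
\[
\Psi\colon\G_1\to\G_2,\qquad\Psi(s,t)=(\psi(s),\psi(t)).
\]
This homeomorphism commutes with the reversal of geodesics. By Lemma \ref{lem:liouville} it takes $L_1$ to $L_2$.

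\subsection{Pulling back holomorphic functions}

\begin{proposition}\label{prop:pullback}
If $u$ is a bounded, continuous, even and fibrewise holomorphic function on $\G_2$, then $u\circ\Psi$ is fibrewise holomorphic on $SM_1$.
\end{proposition}

\begin{proof}
Let $t\in\partial M_i$, and let $A,A'$ be compact arcs in $\partial M_i\setminus\{t\}$. Since $\ell_i$ is continuous, the ratio of the $\tau$-lengths of $A$ and $A'$ is the limit of $L_i(A\times B)/L_i(A'\times B)$ as the arc $B$ shrinks to $t$. So $\psi$ is increasing and affine in the coordinates $\tau$ attached to $t$ and $\psi(t)$. Therefore $\Psi^*$ intertwines the two operators $\Hi_\infty$. By Proposition \ref{prop:transfer}, it preserves even, fibrewise holomorphic functions in $L^2$.

Fix $x\in M_1$. By Lemma \ref{lem:decay} there is a function $h$ on $\G_2$, of the kind described there, such that $h\circ\Psi$ does not vanish identically on $S_xM_1$. For each $n\ge0$ the function $(u^nh)\circ\Psi$ is fibrewise holomorphic. By continuity this holds on the particular fibre $S_xM_1$. Let $f_n$ be its holomorphic extension to the disk.

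The identity $f_n=(f_1/f_0)^nf_0$ continues from the circle to the disk, and $|f_n|\le\|u\|_\infty^n\|h\|_\infty$. Letting $n\to\infty$ gives $|f_1/f_0|\le\|u\|_\infty$ wherever $f_0\neq0$. So $f_1/f_0$ is a bounded holomorphic function. Its boundary value is $u\circ\Psi$.
\end{proof}

\subsection{Rigidity of the fibres}

\begin{lemma}\label{lem:signs}
Let $m\colon\mathbb S^1\to\R$ and $n\colon\mathbb S^1\to\mathbb S^1$ be continuous, with $\deg n=1$. If $mn$ has no negative Fourier modes, then $m$ changes sign at most twice.
\end{lemma}

\begin{proof}
Write $n=e^{i\theta+i\beta}$ with $\beta$ real and continuous. By Zygmund's theorem on conjugate functions, $e^{\Hi\beta-i\beta}$ belongs to the Hardy space $H^2(\DD)$. Multiplying $mn$ by it, we see that $e^{i\theta}me^{\Hi\beta}$ has no negative modes. Since $me^{\Hi\beta}$ is real, it is a trigonometric polynomial of degree at most one. It has the same sign as $m$ almost everywhere.
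\end{proof}

\begin{proposition}\label{prop:pencil}
For each $x\in M_1$, the images under $\Psi$ of the geodesics through $x$ have a common point.
\end{proposition}

\begin{proof}
Let $\gamma_\theta\in\G_2$ be the image of the geodesic through $x$ with direction $\theta$. Then $\gamma_{\theta+\pi}$ is the reverse of $\gamma_\theta$. The forward endpoint of $\gamma_\theta$ winds once around $\partial M_2$, so this loop is homotopic in the annulus $\G_2$ to a fibre of $SM_2$.

For $y\in M_2$, the function $\theta\mapsto u_y(\gamma_\theta)$ has no negative modes, by Proposition \ref{prop_dummy}. The loop $\theta\mapsto n_y(\gamma_\theta)$ has degree one. By Lemma \ref{lem:signs}, $m_y(\gamma_\theta)$ changes sign at most twice.

Now let $\theta_1<\theta_2<\theta_3<\theta_1+\pi$. The geodesics $\gamma_{\theta_1}$ and $\gamma_{\theta_3}$ have linked endpoints, so they cross transversally at a unique point $y_0$. Suppose that $y_0\notin\gamma_{\theta_2}$. For $y$ near $y_0$ the sign of $m_y(\gamma_{\theta_2})$ is then fixed, whereas $m_y(\gamma_{\theta_1})$ and $m_y(\gamma_{\theta_3})$ take all four pairs of signs. We can therefore choose $y$ so that the signs at $\theta_1,\theta_2,\theta_3$ alternate. The signs at $\theta_i+\pi$ are the opposite ones. This gives six sign changes, a contradiction.

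So $\gamma_\theta$ passes through $y_0$ for all $\theta\in[\theta_1,\theta_3]$. The same argument applies to the interval $[\theta_3,\theta_1+\pi]$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F(x)$ be the common point given by Proposition \ref{prop:pencil}. The map $\Psi$ takes the geodesics through $x$ onto those through $F(x)$, since their forward endpoints fill $\partial M_2$. The same construction for $\psi^{-1}$ gives an inverse of $F$.

Let $(s,t)$ be a geodesic that misses $x$. The side on which $x$ lies is determined by the cyclic order of $s$, $t$ and the forward endpoint of the geodesic from $s$ through $x$. Hence $\Psi$ takes the geodesics that separate $x$ from $x'$ onto those that separate $F(x)$ from $F(x')$. By Crofton's formula, these two sets have Liouville measure $4d_1(x,x')$ and $4d_2(F(x),F(x'))$. So $F$ preserves distances, and it is a smooth isometry by the Myers--Steenrod theorem. It maps the geodesic $(s,t)$ to $(\psi(s),\psi(t))$, and therefore induces $\psi$.
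\end{proof}

\section{Boundary rigidity for asymptotically hyperbolic surfaces}\label{sec:ah}

We use the following facts from \cite{GGSU}. A simple asymptotically hyperbolic surface is a disk, and its ideal boundary is $\partial\overline M$. The curvature tends to $-1$ at infinity and has bounded covariant derivatives. For small $\delta>0$, a geodesic that leaves the compact set $\Omega=\{\rho\ge\delta\}$ does not return to it.

\begin{lemma}\label{lem:ah}
A simple asymptotically hyperbolic surface is an Anosov plane.
\end{lemma}

\begin{proof}
Choose $\delta$ so that $K\le-1/2$ outside $\Omega$. If the forward ray of $v$ misses $\Omega$, then $r_-(v)\le-1/\sqrt2$, the stable Jacobi field decays, and $r_-$ depends continuously on $v$. The corresponding statements hold for $r_+$ and backward rays. In particular, $D\ge\sqrt2$ along geodesics that miss $\Omega$.

As $g$ is non-trapping, the Riccati equation propagates the continuity of $r_\pm$ to all of $SM$. A zero of $D$ would give a Jacobi field that decays at both ends. So $D\ge c>0$ over $\Omega$. Once a geodesic has left $\Omega$,
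\[
XD=(-2r_--D)D\ge(\sqrt2-D)D,
\]
and $D$ stays above $\min(c,\sqrt2)$. Reversing time gives the same bound before the geodesic enters $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ah}]
For either metric,
\[
[s_1,s_2,t_1,t_2]=d^R(s_1,t_1)+d^R(s_2,t_2)-d^R(s_1,t_2)-d^R(s_2,t_1).
\]
So the identity of $\partial\overline M$ is a M\"obius map. By Lemma \ref{lem:ah} and Theorem \ref{thm:main}, it is induced by an isometry $F\colon(M,g_1)\to(M,g_2)$. The map $F$ is conformal for the smooth metrics $\bar g_1$ and $\bar g_2$ on the closed disk $\overline M$. By the boundary regularity of conformal maps, it extends to a diffeomorphism of $\overline M$. This extension is the identity on the boundary.
\end{proof}

\end{document}
```

Correction: in the second paragraph of the proof of Proposition `prop:pencil`, the reference `\ref{prop_dummy}` should read `\ref{prop:pullback}`.
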